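\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\End}{End}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\fd}{\mathfrak d}

\title[Curves of large genus with torsion Johnson class]{Curves of large genus with torsion Johnson class in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the curves of sufficiently large genus, over a finitely generated field of characteristic $p$, whose $\ell$-adic Johnson class is torsion. They are the hyperelliptic curves and the curves that are geometrically defined over a finite field. The bound on the genus depends on neither $p$ nor $\ell$. For such genera, torsion of the Johnson class is therefore independent of $\ell$ and equivalent to torsion of the Ceresa cycle in the Chow group. The proof combines heights on the square of the curve with potential theory on its reduction graphs.
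\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, geometrically connected curve of genus $g\ge3$ over a field $K$, and let $\ell$ be a prime invertible in $K$. Bisogno, Li, Litt and Srinivasan \cite{BLLS} attach to the outer Galois action on the pro-$\ell$ fundamental group of $X$ a Galois cohomology class $J(X)$, the \emph{Johnson class}. Rationally it carries the same information as the basepoint-free class of Hain and Matsumoto \cite{HM}. That class is the $\ell$-adic Abel--Jacobi image of the Ceresa cycle $X-X^-$ in $\Jac(X)$, where $X$ is embedded by a divisor class $\xi$ with $(2g-2)\xi=K_X$. We always use this base divisor.

Hyperelliptic curves have torsion Johnson class. The converse was once expected, and \cite{BLLS} disproves it with curves of genus $3$ and $7$. Further examples of small genus, including one-parameter families, are in \cite{LS,QZ}. In characteristic $p$ there is a second source of torsion, namely curves over finite fields. We show that in large genus there is no third.

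\begin{thm}\label{thm:main}
There is an absolute constant $g_0$ with the following property. Let $K$ be a finitely generated field of characteristic $p>0$, and let $X/K$ be a curve of genus $g\ge g_0$. The following are equivalent:
\begin{enumerate}
\item $J(X)$ is torsion for one prime $\ell\ne p$;
\item $J(X)$ is torsion for every prime $\ell\ne p$;
\item the Ceresa cycle of $X_{\bar K}$ is torsion in the Chow group;
\item $X_{\bar K}$ is hyperelliptic or is defined over $\bar{\mathbb F}_p$.
\end{enumerate}
\end{thm}

The implication (1)$\Rightarrow$(3) is a case of the conjectural rational injectivity of the $\ell$-adic Abel--Jacobi map. We deduce the theorem from a statement about the Beilinson--Bloch height of the Gross--Schoen cycle $\Delta_\xi$ on $X^3$ \cite{GS}.

\begin{thm}\label{thm:height}
Let $K$ be the function field of a curve over an algebraically closed field of any characteristic. Let $X/K$ be non-isotrivial and non-hyperelliptic, of genus $g\ge g_0$. After a finite extension of $K$, there is $t\in\End\Jac(X)$ with
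$$\langle\Delta_\xi,(1\otimes1\otimes t)\Delta_\xi\rangle\ne0 .$$
In particular, $J(X)$ has infinite order for every $\ell$ invertible in $K$.
\end{thm}

\begin{cor}\label{cor:L}
Let $X$ be a non-isotrivial, non-hyperelliptic curve of genus $g\ge g_0$ over a global function field. Then the $L$-function of $H^3_{\mathrm{prim}}(\Jac(X))$ vanishes at its centre $s=2$.
\end{cor}

\begin{remark}
The closest earlier result is due to Zhang. He proved the conclusions of Theorem~\ref{thm:height} and Corollary~\ref{cor:L}, in every genus $g\ge3$, for non-isotrivial curves with good reduction everywhere \cite[\S\S1.3, 1.5]{Zh10}. Our work concerns the places of bad reduction, which can cancel the global term in his height formula. In characteristic zero, the Ceresa cycle is known to be non-torsion for very general curves \cite{Ce} and generically on subvarieties of $\mathcal M_g$ of small codimension \cite{CP}. Its torsion locus is studied in \cite{GZ,Ha,KT}, and \cite{SS} proves non-vanishing for a positive proportion of plane curves. The authors of \cite{BLLS} ask whether non-hyperelliptic curves with torsion Ceresa class can move in a family. Theorem~\ref{thm:height} shows that they cannot if $g\ge g_0$.
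\end{remark}

\begin{remark}
We prove nothing about curves defined over number fields, or about algebraic equivalence. We have not computed $g_0$.
\end{remark}

\subsection*{Outline of the paper}
In Section~\ref{sec:heights} we convert torsion of $J(X)$ into the vanishing of triple intersection numbers on $X\times X$, and set up the local theory. In Section~\ref{sec:torsion} we show that this vanishing produces a self-correspondence of bounded degree with many fixed points. We then show that the correspondence is an involution, and finally that the quotient by this involution is rational. Hodge theory is not used, and inseparable correspondences are allowed throughout.

The framework is that of \cite{Zh93,Zh10}. Applying Riemann--Roch on a threefold to combinations of the diagonal and the fibres is an idea of Vojta \cite{Vo}. The use of the Hodge index theorem on products of curves follows \cite{dJ,LSW,Wi}. Double covers play a similar exceptional role in slope inequalities \cite{LZ}.

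\section{Johnson classes, heights and reduction graphs}\label{sec:heights}

Let $K=k(B)$, where $B$ is a smooth projective curve over an algebraically closed field $k$. We extend $K$ finitely whenever convenient, so that all curves have stable reduction and all maps under discussion are defined over $K$. Let $\cX\to B$ be the stable model of $X$. The notation $a\ll b$ means $a\le Cb$, with $C$ absolute unless we say otherwise.

\subsection{Adelic classes}
We use integrable adelic line bundles with real coefficients \cite{Zh95}, written additively. A real number $c$ also stands for $c$ times a fibre over $B$. A class is \emph{nef} if it is a uniform limit of nef classes on models. If $L_0$ has a section with divisor $D$ and Green functions $U_v$, then on a surface \cite{CT}
\begin{equation}\label{eq:induction}
L_0\cdot L_1\cdot L_2=(L_1\cdot L_2)|_D+\sum_v\int U_v\,c_1(L_1)c_1(L_2).
\end{equation}

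For a function $h$ on a finite subgraph of an analytic curve, extended by retraction, put $\cD(h)=\int|dh|^2$. Pullback by a map of degree $d$ multiplies $\cD$ by $d$. The \emph{energy} of a measure $\sigma$ of mass zero is $\sup_h(\int h\,\sigma)^2/\cD(h)$. For a class $L$ of degree zero on a curve, put $\|L\|^2=-L^2$. The Hodge index theorem \cite{Zh93,YZ} says that $\|\cdot\|$ is a seminorm, and that $\|L\|^2$ is the N\'eron--Tate height of $L$ plus the sum over $v$ of the energies of $c_1(L)$. This fixes our normalization of the N\'eron--Tate pairing $\langle\ ,\ \rangle$.

Let $\omega_a$ and $\Delta_a$ be the admissible dualizing sheaf and diagonal \cite{Zh93}. Put
$$w=\omega_a^2,\qquad \xi=\omega_a/(2g-2),\qquad [x]=x-\xi\in\Jac(X)\otimes\mathbb Q .$$
A subscript $1$ or $2$ on a class on $X$ denotes its pullback to $X\times X$. For $t\in\End\Jac(X)\otimes\mathbb R$, let $P_t$ be the canonically metrized Poincar\'e class on $X\times X$ with height function $-\langle t[x],[y]\rangle$. Put $Q_t=-P_t|_\Delta$, $P=P_1$ and $Q=Q_1$. The classes $Q$ and $\xi$ are nef, and
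\begin{equation}\label{eq:basic}
\Delta_a=P+\xi_1+\xi_2-\xi^2,\qquad Q=2g\xi-\xi^2,\qquad Q^2=\frac{g\,w}{g-1}.
\end{equation}
Write $\dagger$ for the Rosati involution and $\Tr$ for the trace on $H^1$. For a class $L$ on $X$, the Deligne pairing along the second factor gives $P_s\cdot P_t\cdot L_1=-Q_{s^\dagger t}\cdot L$.

\subsection{From the Johnson class to heights}
By \cite[Theorem 2.3.5]{Zh10},
$$\langle\Delta_\xi,(t_1\otimes t_2\otimes t_3)\Delta_\xi\rangle=P_{t_1}\cdot P_{t_2}\cdot P_{t_3}.$$
Our standing hypothesis will be:
\begin{equation}\tag{H}
\text{$X$ is non-isotrivial, and $P^2\cdot P_t=0$ for all $t\in\End\Jac(X_{\bar K})$.}
\end{equation}

\begin{lemma}\label{lem:reduction}
If $X$ is non-isotrivial and $J(X)$ is torsion, then \textup{(H)} holds.
\end{lemma}

\begin{proof}
By \cite[\S2.3]{BLLS} and \cite{HM}, $J(X)$ is torsion exactly when the Abel--Jacobi class of the Ceresa cycle is. This comparison is an identity of classes on the moduli stack over $\mathbb Z[1/\ell]$, so it holds in every characteristic other than $\ell$. The Ceresa cycle and $\Delta_\xi$ are images of each other under correspondences \cite[\S1.5]{Zh10}. Hence $z=(1\otimes1\otimes t)\Delta_\xi$ has trivial rational Abel--Jacobi class.

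The height pairing over a function field factors through this class \cite[\S1]{Be}. Here is the argument in our case. On the regular model of $X^3$ constructed in \cite{GS}, the class of the closure of $z$ vanishes over an affine open subset of $B$, by the Leray spectral sequence. By weights, it is a sum of Gysin images from components of fibres. The Gross--Schoen extension of $\Delta_\xi$ is numerically trivial on these components. They are blow-ups of products of curves, so it is homologically trivial on them as well. The pairing is therefore zero.
\end{proof}

\subsection{Reduction graphs}
Fix a place $v$. Let $\Gamma$ be the metrized dual graph of $\cX_v$, with total length $\delta_v$, canonical divisor $K_\Gamma$, admissible measure $\mu$ and Green function $G$. Thus $c_1(\xi)=\mu$. If $(\psi_j)$ is a $\cD$-orthonormal basis of the functions of $\mu$-mean zero, then $G(x,z)=\sum_j\psi_j(x)\psi_j(z)$. In particular,
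\begin{equation}\label{eq:point}
\Big|h(x)-\int h\,\mu\Big|^2\le G(x,x)\,\cD(h).
\end{equation}
The function $G(\cdot,z)$ is the potential of a unit flow, so its slopes are at most $1$. Hence $G(x,x)$ is $2$-Lipschitz. Its Laplacian is $\pm(K_\Gamma-(2g-2)\mu)$, and $\omega_{\cX/B}$ is obtained from $\omega_a$ by adding the function $G(x,x)$ \cite{Zh93}. Put
$$\theta_v=2g\int G(x,x)\,\mu .$$

Let $\varphi_v$ and $\epsilon_v=\int G(x,x)(K_\Gamma+(2g-2)\mu)$ be Zhang's invariants. We use four results, valid in every genus $g\ge2$ and every characteristic:
\begin{itemize}
\item $P^3=\frac{2g+1}{2g-2}w-\sum_v\varphi_v$ \cite[Theorem 1.3.1]{Zh10};
\item $\delta_v\ll\varphi_v$ \cite{Ci};
\item $\delta_v+\epsilon_v-2\varphi_v=\frac32\delta_v-6\tau(\Gamma)$, where $\tau(\Gamma)\ge0$ is the tau invariant \cite[Proposition 9.2]{dJ};
\item $w\ge\frac{g-1}{2g+1}\sum_v\varphi_v$ \cite[\S6]{LSW}.
\end{itemize}
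The last three give, for every curve of genus at least $2$,
\begin{equation}\label{eq:budget}
\sum_v(\delta_v+\theta_v)\ll w .
\end{equation}
If $w=0$, then $\cX$ is smooth with $\omega_{\cX/B}^2=0$, hence isotrivial \cite{Sz}. So (H) implies $w>0$.

The function $G$ takes both signs. We compare it with a non-negative function by grounding the graph. For a non-empty finite set $S\subset\Gamma$, let $G_S\ge0$ be the Green function vanishing on $S$. Its slopes are at most $1$, and $G_S(x,z)\le G_S(x,x)$. The value $G_S(x,x)$ is the resistance from $x$ to $S$, a $1$-Lipschitz function of $x$.

\begin{lemma}\label{lem:ground}
For each $m\ge1$ there is a set $S$ of at most $m$ points such that
\begin{equation}\label{eq:ground}
G(x,z)=G_S(x,z)-U(x)-U(z)+c+\sum_{e}e(x)e(z),
\end{equation}
where $U=\int G_S(\cdot,z)\,\mu(dz)$ and $c=\int U\mu=\cD(U)$. Here $e$ runs over fewer than $m$ functions, harmonic off $S$, with $\cD(e)=1$. Moreover,
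$$c\le\frac{\theta_v}{mg},\qquad \max_{s\in S}G(s,s),\ \sup e^2\le\frac{m\theta_v}g,\qquad\int G_S(x,x)\,\mu\le\frac{2\theta_v}g .$$
\end{lemma}

\begin{proof}
Choose $s_1,\dots,s_m$ independently according to $\mu$, with empirical measure $\mu_S$. Both $\frac1m\sum G(s_i,s_i)$ and $m$ times the energy of $\mu_S-\mu$ have expectation $\theta_v/2g$. So for some choice both are at most $\theta_v/g$.

Modulo constants, the space of functions is the $\cD$-orthogonal sum of those vanishing on $S$ and those harmonic off $S$. Let $(e)$ be an orthonormal basis of the second summand, with $\mu$-mean zero. This gives \eqref{eq:ground}. The bound on $c$ follows from $c=\int U(\mu-\mu_S)$. The bound on $e$ follows from \eqref{eq:point} and the maximum principle. Finally, for $s\in S$,
$$G_S(x,x)\le G(x,x)+G(s,s)-2G(x,s).$$
Choose $s$ with $G(s,s)\le\theta_v/g$ and integrate.
\end{proof}

\subsection{Curvature of Poincar\'e classes}
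The reduction of $\Jac(X)$ at $v$ gives the Euclidean space $H_1(\Gamma,\mathbb R)$ and the product of the Jacobians of the components of $\cX_v$. A homomorphism of Jacobians induces a linear map between the first objects and a homomorphism between the second. We regard such pairs, with real coefficients, as operators. They have adjoints $\dagger$ and a positive trace $\Tr$, equal to twice the linear trace plus the trace on $H^1$. These extend the global $\dagger$ and $\Tr$.

Define a positive operator-valued measure $\Omega$ on $\Gamma$, of total mass $1$, as follows. At a vertex, its mass is the projector onto the Jacobian of that component. On an edge it is $\lambda_x\lambda_x^\dagger\,dx$, where $\lambda_x\in H_1(\Gamma,\mathbb R)$ represents evaluation of harmonic forms at $x$. Then $\Tr\Omega=2g\mu$. For $x\ne z$ in the interiors of edges,
\begin{equation}\label{eq:beta}
\beta(x,z):=(\lambda_x,\lambda_z)=-\partial_x\partial_zG(x,z),
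\end{equation}
because $\partial_x\partial_zG$ is the kernel of the orthogonal projection onto exact forms. Write $\Omega(h)=\int h\,\Omega$. Then $\|\Omega(h)\|\le\sup|h|$ and $\Omega(h)^2\le\Omega(h^2)$.

Let $f\colon Z\to X$ be finite, possibly inseparable. We tacitly compose $f$ with the retraction onto $\Gamma$. The projection formula, on edges and on components, gives
\begin{equation}\label{eq:funct}
\Omega_Z(h\circ f)\,f^*=f^*\,\Omega(h).
\end{equation}
Moreover, $f_*\Omega_Zf^*$ is the pullback of the measure $\Omega$, formed with local degrees.

Let $\cP_a$ be a canonically metrized class on $Z\times X$ with height $-\langle\Lambda(u),[z]\rangle$, where $\Lambda\colon Z\to\Jac(X)$ is a real combination of morphisms. Here $a\colon\Jac(X)\to\Jac(Z)$ is the adjoint of the homomorphism induced by $\Lambda$. Gubler's description of canonical measures \cite[\S6]{Gu} gives
\begin{equation}\label{eq:curv}
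c_1(Q_t)=\Tr(t\Omega),\qquad c_1(\cP_a)c_1(\cP_b)=-\Tr\big(a^\dagger\Omega_Z(du)\,b\,\Omega(dz)\big).
\end{equation}
The second measure lives on the product of the two graphs. On a product of edges it is the mixed Monge--Amp\`ere measure of two bilinear functions. On a product of vertices it is the intersection number on the product of the two components. On an edge times a vertex it is zero. The Green function of $\Delta_a$ equals $G$ on the product of the graphs.

Now compute $P\cdot P_t\cdot\Delta_a$ in two ways, by \eqref{eq:induction} and by \eqref{eq:basic}. Under (H), for symmetric $t$,
\begin{equation}\label{eq:slot}
\sum_v\iint G(x,z)\Tr\big(t\,\Omega(dx)\Omega(dz)\big)=Q\cdot Q_t+2\,Q_t\cdot\xi-\xi^2\Tr t .
\end{equation}
For $t=1$ the right side is at least $w$.

\begin{lemma}\label{lem:fixed}
Let $f_1\ne f_2\colon Z\to X$ have degree at most $d$, and let $P|_Z=(f_1,f_2)^*P$. Let $e$ be a function on $\Gamma$ with $\cD(e)=1$, and put $h=|e\circ f_1-e\circ f_2|$. Then
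$$\cD(h)\le4d,\qquad\int h\,c_1(P|_Z)\le4d\sqrt{\delta_v}.$$
\end{lemma}

\begin{proof}
The first bound is clear. By \eqref{eq:basic}, $c_1(P|_Z)\le c_1(\Delta_a|_Z)$. The function $h$ vanishes wherever $f_1$ and $f_2$ have the same retraction, in particular on the divisor of coincidences. Elsewhere, the Green function of that divisor is $G(f_1u,f_2u)$. Since the slopes of $G$ are at most $1$, this function has $\cD\le4d\delta_v$. Now apply the Poincar\'e--Lelong formula and Cauchy--Schwarz.
\end{proof}

\section{Curves with torsion Johnson class}\label{sec:torsion}

Throughout this section $X$ satisfies (H). On the surface $X\times X$ we write $F_1,F_2$ for the two fibre classes, so that $P$ is numerically $\Delta-F_1-F_2$.

\subsection{A correspondence with many fixed points}

\begin{prop}\label{prop:exists}
There is an absolute constant $\lambda\in(0,1)$ such that, for $g$ sufficiently large, the class $\lambda g(F_1+F_2)-P$ is not nef on $(X\times X)_{\bar K}$.
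\end{prop}

The proof uses two auxiliary classes. The first is a substitute for $\xi$ of square zero. Approximate $\xi$ by an ample $\mathbb Q$-divisor $L$ of generic degree $1$ on a model of $X$, with $L\cdot\xi\le2\xi^2$. Blow up the base scheme of a general pencil in $|nL|$, and let $H$ be $1/n$ times the moving part. Then $H$ is nef of generic degree $1$, and $L-H$ is effective. Hence
\begin{equation}\label{eq:H}
H^2=0,\qquad H\cdot\xi\ll w/g^2,\qquad\|H-\xi\|^2\ll w/g^2 .
\end{equation}

The second is an extension of the diagonal. Let $\cY\to\cX$ be the stabilization of the family $\cX\times_B\cX\to\cX$ (second projection) along its diagonal section, and let $E\subset\cY$ be the resulting section. Thus $\cY$ is the pullback of $\overline{\mathcal M}_{g,2}$ to $B$, and it is symmetric in the two factors. The divisor $E$ is Cartier and nef on the fibres of $\cY\to\cX$, and $E|_E=-\omega_{\cX/B}$. By the definition of the admissible pairing, $\Delta_a$ is obtained from $E$ by adding the functions $G(x,y)$.

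\begin{lemma}\label{lem:E}
For $L\in\{\xi_1,\xi_2,H_1,H_2,E,P\}$ we have $E^2\cdot L=-\omega_{\cX/B}\cdot L|_\Delta$. For $L\in\{\xi_1,P\}$ and $L'\in\{\xi_1,P,H_1,H_2\}$ we have $E\cdot L\cdot L'=(L\cdot L')|_\Delta$.
\end{lemma}

\begin{proof}
The first formula holds for $E$ and for classes pulled back from one factor, by adjunction and the projection formula. It also holds for the function $G$, since both sides are then $-\int G(x,x)K_\Gamma$. So it holds for $P$, by \eqref{eq:basic}.

For $L=L'=P$, the second formula follows from \eqref{eq:induction}, because the Green function of $E$ vanishes on the product of the graphs. In the other cases $\int G\,c_1(L)c_1(L')=0$, so $E$ may be replaced by $\Delta_a$. The formula then follows from \eqref{eq:basic}.
\end{proof}

\begin{lemma}\label{lem:RR}
Let $\alpha,b>0$ be rational, and put $V=b(H_1+H_2)+\alpha\xi_1-(1+\alpha)P+\alpha E$. If the generic fibre $V_K$ is nef, then
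$$V^3\le3\,V_K^2\,(V\cdot H_1\cdot H_2).$$
\end{lemma}

\begin{proof}
Put $s=g(1+\alpha)/\alpha$. By \eqref{eq:basic}, the class $\alpha\xi_1-(1+\alpha)P$ has height
$$\frac\alpha{2g}\Big(\big|[x]+s[y]\big|^2+\xi^2-s^2\big|[y]\big|^2\Big).$$
So $V$ is the sum of a nef class, $\alpha E$, and a class pulled back from the second factor. Approximate the first and last terms by model classes and add a small ample class. It suffices to treat the resulting $\mathbb Q$-line bundle $V'$. It lives on a projective model $\cY'$ that maps to a model $\cX'$ of the second factor. It is ample relative to $\cX'$, and ample on $X\times X$.

Take a rational number $c>V'\cdot H_1\cdot H_2$, and let $n$ be large and divisible. Since $H_1$ and $H_2$ are nef, $n(V'-c)$ has no non-zero section. Its higher direct images on $\cX'$ vanish; let $\mathcal F$ be its direct image. The first direct image of $\mathcal F$ on $B$ is a torsion sheaf, by ampleness on $X\times X$. Hence $H^2(\cX',\mathcal F)=0$, and $\chi(n(V'-c))\le0$. Riemann--Roch gives $(V'-c)^3\le0$, that is, $V'^3\le3c\,V_K'^2$.
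\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exists}]
Let $\alpha,\lambda\in(0,1)$ be rational, put $b=\lambda g$, and suppose that $b(F_1+F_2)-P$ is nef. Write $V=bM+A$, where
$$M=H_1+H_2,\qquad A=C+\alpha E,\qquad C=\alpha\xi_1-(1+\alpha)P .$$
Then $V_K=(b+2\alpha)F_1+(b+\alpha)F_2-P$ is nef, and $V_K^2=2b^2+O(g)$. Put $z=A\cdot H_1\cdot H_2$. Since $H^2=0$, we have $V\cdot H_1\cdot H_2=z$ and
$$V^3=6b^2z+3b\,M\cdot A^2+A^3 .$$
The terms in $b^2$ cancel in Lemma~\ref{lem:RR}, leaving
\begin{equation}\label{eq:key}
A^3+3b\,M\cdot A^2\le O(g|z|).
\end{equation}

We estimate the three terms. Up to sign, $P\cdot H_1\cdot H_2$ is the N\'eron--Tate height of $H-\xi$. The number $(\Delta_a-E)\cdot H_1\cdot H_2$ is the sum of the energies of the retractions of $c_1(H-\xi)$. Both are at most $\|H-\xi\|^2$. So \eqref{eq:basic} and \eqref{eq:H} give $|z|\ll w/g^2$.

By Lemma~\ref{lem:E}, $M\cdot A^2$ is a combination, with bounded coefficients, of $\xi^2$, $H\cdot\xi$, $H\cdot Q$ and $H\cdot\omega_{\cX/B}$. The first three are $O(w/g)$. So is the last, because \eqref{eq:budget} and \eqref{eq:H} give
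$$H\cdot\omega_{\cX/B}\le H\cdot\omega_a+\sum_v\frac{\theta_v}{2g}+2\Big(\sum_v\delta_v\Big)^{1/2}\|H-\xi\|\ll\frac wg .$$
Thus $|3b\,M\cdot A^2|\ll\lambda w$.

Finally, $C^3=O(w/g)$, because $P^3=0$. Since $C|_\Delta=\alpha\xi+(1+\alpha)Q$, Lemma~\ref{lem:E} gives
$$E\cdot C^2\ge Q^2\ge w,\qquad|E^2\cdot C|\ll w,\qquad E^3=\omega_{\cX/B}^2\ge0 .$$
So $A^3\ge(3\alpha-O(\alpha^2)-O(1/g))w$. Dividing \eqref{eq:key} by $w>0$ gives $\alpha\ll\alpha^2+\lambda+1/g$. This is false if $\alpha$ is small, $\lambda$ is much smaller, and $g$ is large.
\end{proof}

\subsection{The correspondence is an involution}

\begin{prop}\label{prop:involution}
Let $\lambda\in(0,1)$ and $\varepsilon\in(0,\frac18]$, and let $g$ be sufficiently large in terms of them. Let $D\subset X\times X$ be a geometrically integral curve with $P\cdot D>\lambda g\,(F_1+F_2)\cdot D$. Then $D$ is the graph of an involution whose quotient has genus at most $\varepsilon g$.
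\end{prop}

In this subsection, implied constants may depend on $\lambda$ and $\varepsilon$. The curve $D$ is neither a fibre nor the diagonal. Let $Z$ be its normalization, with projections $f_1\ne f_2$ to $X$ of degrees $d_1,d_2$. Put $t=f_{2*}f_1^*$ and $n=P\cdot D=-\Tr t$.

At least one $f_i$ is separable. Adjunction and Riemann--Hurwitz therefore give $-D^2\le(2g-2)\max d_i$. Since $\Tr(t^\dagger t)=2d_1d_2-D^2$, Cauchy--Schwarz gives
\begin{equation}\label{eq:n}
n^2\le2g\,(2d_1d_2+2g\max d_i).
\end{equation}
Hence $d_i\le8/\lambda^2$ for large $g$, and the numbers $W_i=n/(2gd_i)$ satisfy $\lambda/2\le W_i\ll1$. Define
$$a_1=f_2^*+W_1f_1^*,\qquad a_2=f_1^*+W_2f_2^*,\qquad L_i=P|_Z-W_if_i^*Q .$$
The classes $L_i$ have degree zero. Put $\fd=\|L_1\|^2+\|L_2\|^2$. Let $\fd_v$ be the sum of the energies of $c_1(L_1)$ and $c_1(L_2)$ at $v$, so that $\sum_v\fd_v\le\fd$. Up to a constant, $L_2-L_1=n(f_1^*\xi/d_1-f_2^*\xi/d_2)$. It follows that
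\begin{equation}\label{eq:close}
f_1^*\xi\cdot f_2^*\xi\ll\frac{w+\fd}{g^2},\qquad\Big|\int h\Big(\frac{f_1^*\mu}{d_1}-\frac{f_2^*\mu}{d_2}\Big)\Big|\ll\frac{\sqrt{\fd_v\cD(h)}}g .
\end{equation}

For a family of functions $k=(k_v(u,z))$ and a homomorphism $a\colon\Jac(X)\to\Jac(Z)$ with real coefficients, put
$$[k,a]=\sum_v\iint k_v(u,z)\Tr\big(a^\dagger\Omega_Z(du)\,a\,\Omega(dz)\big).$$
If $k\ge0$, this is a positive semidefinite quadratic form in $a$. Put $G^i(u,z)=G(f_iu,z)$, and define $G_S^i$ likewise. We require three lemmas.

\begin{lemma}\label{lem:identity}
For $i=1,2$, we have $[G^i,a_i]+\|L_i\|^2=O\big((w+\fd)/g\big)$.
\end{lemma}

\begin{proof}
Take $i=2$. On $Z\times X$, put $P^j=(f_j\times1)^*P$ and $\cP=P^1+W_2P^2$, where the superscripts are indices. Thus $\cP=\cP_{a_2}$, with $\Lambda(u)=[f_1u]+W_2[f_2u]$. The restriction of $\cP$ to the graph of $f_2$ is $L_2$. By \eqref{eq:induction} and \eqref{eq:curv},
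$$\cP\cdot\cP\cdot(f_2\times1)^*\Delta_a=-\|L_2\|^2-[G^2,a_2].$$

Now expand $\Delta_a$ by \eqref{eq:basic}. The norm of $P^2$ under $f_1\times1$ is $P_t+\eta_2$, where $\eta$ is a class of degree zero on $X$ with $\eta\cdot\xi=0$. Then $P\cdot P\cdot\eta_2=-Q\cdot\eta=0$, so $P^1\cdot P^1\cdot P^2=0$ by (H). In the same way $P^1\cdot P^2\cdot P^2=0$ and $P^2\cdot P^2\cdot P^2=0$. The remaining terms add up to
$$-|\Lambda|^2\cdot f_2^*\xi-Q_{a_2^\dagger a_2}\cdot\xi+\xi^2\Tr(a_2^\dagger a_2),$$
where $|\Lambda|^2$ is the nef class on $Z$ with height $|\Lambda(u)|^2$. The class $2f_1^*Q+2W_2^2f_2^*Q-|\Lambda|^2$ is also nef, and $a_2$ has bounded operator norm. So \eqref{eq:close} bounds all three terms.
\end{proof}

Fix an integer $m$, and choose $S$ and the functions $e$ at each place as in Lemma~\ref{lem:ground}.

\begin{lemma}\label{lem:small}
If $g$ is sufficiently large in terms of $m$, then
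$$\fd+\sum_{i=1}^2\Big([G^i_S,a_i]+\sum_v\sum_e\Tr\big(a_i^\dagger a_i\,\Omega(e)^2\big)\Big)\ll\frac wm .$$
All the terms on the left are non-negative.
\end{lemma}

\begin{proof}
We insert \eqref{eq:ground} into $[G^2,a_2]$ and work at one place. Write $a=a_2$, and note that $\Tr(a^\dagger\Omega_Za)\ll g(f_1^*\mu+f_2^*\mu)$. The term $c$ contributes positively. The term $U(z)$ contributes $O(gc)$. By \eqref{eq:close}, the term $U(f_2u)$ contributes $O(gc+\sqrt{c\,\fd_v})$. Together these are $O(\theta_v/m+\sqrt{\theta_v\fd_v/g})$.

Each function $e$ contributes $\Tr(a^\dagger\,\Omega_Z(e\circ f_2)\,a\,\Omega(e))$. By \eqref{eq:funct},
$$\Omega_Z(e\circ f_2)\,a=a\,\Omega(e)+\Omega_Z(e\circ f_2-e\circ f_1)\,f_1^* .$$
With $h=|e\circ f_1-e\circ f_2|$, the contribution is therefore
$$\Tr\big(a^\dagger a\,\Omega(e)^2\big)+O\Big(g\sup|e|\int h\,(f_1^*\mu+f_2^*\mu)\Big).$$
Lemma~\ref{lem:fixed} gives
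$$\frac n{d_i}\int h\,f_i^*\mu=\int h\,c_1(P|_Z)-\int h\,c_1(L_i)\ll\sqrt{\delta_v}+\sqrt{\fd_v}.$$
Since $n/d_i\ge\lambda g$, the error from $e$ is $O(\sqrt{m\theta_v(\delta_v+\fd_v)/g})$.

Sum over $e$ and $v$, using \eqref{eq:budget}. The total error is $O(w/m+m^{3/2}(w+\fd)/\sqrt g)$. The same holds for $[G^1,a_1]$. Now apply Lemma~\ref{lem:identity}. Once $g/m^5$ is large, the errors involving $\fd$ are absorbed on the left.
\end{proof}

The third lemma controls the region where $G^2_S$ is much larger than $G^1_S$.

\begin{lemma}\label{lem:cacc}
Let $R\ge2$, and put $\rho=\max(G^2_S-R\,G^1_S,\,0)$. If $g$ is sufficiently large in terms of $m$, then
$$[\rho,f_1^*]\ll\frac wR+\frac wm .$$
\end{lemma}

\begin{proof}
Write $x=f_1u$ and $x'=f_2u$. The atoms of $\Tr(f_{1*}\Omega_Z(du)f_1^*\,\Omega(dz))$ lie on $z=x$. There $\rho=0$, because $G_S(x',x)\le G_S(x,x)$. The rest of this measure is the pullback of $2\beta(x,z)^2\,dx\,dz$.

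Fix $u$ such that $x$ is not a vertex and $x\notin S$. Let $O=\{z:\rho(u,z)>0\}$. This set misses $S$ and a neighbourhood of $x$. If it is non-empty, then $\rho(u,\cdot)$ is its Green function with pole $x'$. Let $\psi$ be harmonic on $O$. Since $(\psi^2)''=2|\psi'|^2$, integration by parts gives the Caccioppoli-type bound
\begin{equation}\label{eq:cacc}
\int\rho(u,z)\,|\psi'(z)|^2\,dz\le\tfrac12\sup_O\psi^2 .
\end{equation}

The function $h(z)=\partial_xG_S(x,z)$ is harmonic off $S\cup\{x\}$, vanishes on $S$, and satisfies $|h|\le1$. By the maximum principle, $|h(z)|\le G_S(x,z)/G_S(x,x)$. On $O$ we have $G_S(x,z)\le G_S(x',x')/R$. By \eqref{eq:beta} and \eqref{eq:ground},
$$\beta(x,z)=-h'(z)-\sum_ee'(x)e'(z).$$
Let $\Phi$ be the trace under $f_1$ of the function $u\mapsto G_S(f_2u,f_2u)$, restricted to $\Gamma$. It is $O(1)$-Lipschitz, and $\Phi(x)\ge G_S(x',x')$. Applying \eqref{eq:cacc} to $h$ and to each $e$, we get
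\begin{equation}\label{eq:ptwise}
\int\rho\,\beta^2\,dz\le\min\Big(1,\frac{\Phi(x)}{R\,G_S(x,x)}\Big)^2+\frac{m^2\theta_v}g\sum_ee'(x)^2 .
\end{equation}
The last term has integral at most $m^3\theta_v/g$ over $x$.

Let $\Sigma$ consist of $S$ and the vertices of $\Gamma$. Suppose that $\sigma\in\Sigma$ is nearest to $x$, at distance $r$. Then $G_S(x,x)\ge r/2$ and $\Phi(x)\le\Phi(\sigma)+O(r)$. Integrating over each half of each segment of $\Gamma\setminus\Sigma$, we find that the first term of \eqref{eq:ptwise} has integral
$$\ll\frac1R\Big(\delta_v+\sum_{\sigma\in\Sigma}\operatorname{val}(\sigma)\,\Phi(\sigma)\Big).$$
By \eqref{eq:close} and Lemma~\ref{lem:ground}, $g\int\Phi\,\mu\ll\theta_v+\sqrt{\delta_v\fd_v}$. At a vertex, stability gives $\operatorname{val}(\sigma)\le3K_\Gamma(\sigma)$. Moreover $\int\Phi\,K_\Gamma=(2g-2)\int\Phi\,\mu+O(\delta_v)$, since $\Phi$ and $G(x,x)$ are $O(1)$-Lipschitz. For $\sigma\in S$, \eqref{eq:point} gives $\Phi(\sigma)\le\int\Phi\,\mu+O(\sqrt{m\theta_v\delta_v/g})$.

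For $g\ge m^5$, the expression in parentheses is thus $O(\delta_v+\theta_v+\fd_v)$. Sum over $v$, using \eqref{eq:budget} and Lemma~\ref{lem:small}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:involution}]
We first show that $W_1W_2>1-\varepsilon$. Suppose not. Then
$$f_1^*=\frac{a_2-W_2a_1}{1-W_1W_2}$$
is a combination of $a_1$ and $a_2$ with bounded coefficients. In particular $d_1=f_{1*}f_1^*\ll a_1^\dagger a_1+a_2^\dagger a_2$. So Lemma~\ref{lem:small} gives
\begin{equation}\label{eq:two}
[\min(G^1_S,G^2_S),f_1^*]\ll\frac wm,\qquad\sum_v\sum_e\Tr\Omega(e)^2\ll\frac wm .
\end{equation}
By \eqref{eq:ground}, and \eqref{eq:slot} with $t=1$,
$$w\le\sum_v\Big(\iint G_S\Tr\big(\Omega(dx)\Omega(dz)\big)+\sum_e\Tr\Omega(e)^2\Big).$$
Hence $[G^2_S,f_2^*]\ge w/2$ for large $m$. We have $f_1^*=a_2-W_2f_2^*$ and $[G^2_S,a_2]\ll w/m$. The triangle inequality therefore gives $[G^2_S,f_1^*]\gg w$ for large $m$.

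On the other hand, $G^2_S\le R\min(G^1_S,G^2_S)+\rho$. Take $R=\sqrt m$. Then \eqref{eq:two} and Lemma~\ref{lem:cacc} give $[G^2_S,f_1^*]\ll w/\sqrt m$. This is a contradiction for $m$ large in terms of $\lambda$ and $\varepsilon$.

By \eqref{eq:n}, $W_1W_2\le1/g+1/\min d_i$. So one $d_i$ equals $1$, and $D$ is the graph of a self-map of $X$ or its transpose. An inseparable self-map would make $X$ isomorphic to a Frobenius twist of itself, hence defined over $\bar{\mathbb F}_p$. This is excluded by (H). So $D$ is the graph of an automorphism $\sigma$, with $\Tr\sigma\le-2g(1-\varepsilon)$.

The eigenvalues $\zeta$ of $\sigma$ on $H^1$ satisfy $|1-\zeta^2|\le2|1+\zeta|$. Averaging the squares gives $\Tr\sigma^2\ge(2-8\varepsilon)g>2$. By the Lefschetz formula, $\sigma^2=1$. The quotient has genus $(2g+\Tr\sigma)/4\le\varepsilon g$.
\end{proof}

\subsection{Double covers of curves of small genus}

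\begin{prop}\label{prop:double}
There is an absolute constant $\varepsilon\in(0,\frac18]$ such that, for $g$ sufficiently large, $X$ has no involution whose quotient has genus $\gamma$ with $1\le\gamma\le\varepsilon g$.
\end{prop}

\begin{proof}
Let $\sigma$ be such an involution, with quotient $\pi\colon X\to Y$. Put $t=(1+\sigma)/2$ and $N=Q\cdot Q_t$. At each place, let $\mu_Y$ and $G_Y$ be the canonical measure and Green function on the graph $\Gamma_Y$ of $Y$, and put $\tau_v=\int G_Y(y,y)\,\mu_Y$. If $\gamma=1$, then $\Gamma_Y$ is a point, or a circle of length $12\tau_v$ with its Haar measure. We have $c_1(Q_t)=2\gamma\mu'$, where $\mu'=\pi^*\mu_Y/2$.

Put $\eta=\|Q_t/2\gamma-Q/2g\|^2$, and let $\eta_v$ be the energy of $\mu'-\mu$, so that $\sum_v\eta_v\le\eta$. Expanding the square gives
\begin{equation}\label{eq:N}
N=2g\gamma\,\eta+\frac g{2\gamma}\,Q_t^2+\frac\gamma{2g}\,Q^2 .
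\end{equation}
All three terms are non-negative, and $N\ge\gamma w/2g>0$. Put $\kappa_v=\eta_v+\delta_v/g^2$. Then \eqref{eq:budget} and \eqref{eq:N} give $\sum_v\kappa_v\ll N/(g\gamma)$.

Choose the basis $(\psi_j)$ to consist of functions that are even or odd under $\sigma$. Since $Q_t\cdot\xi\ge0$ and $2\gamma\xi^2\ll N/g$, formula \eqref{eq:slot} gives
\begin{equation}\label{eq:lower}
I:=\sum_v\sum_j\Tr\big(t\,\Omega(\psi_j)^2\big)\ge N/2 .
\end{equation}
We shall contradict this, using $\Tr(t\,\Omega(\psi)^2)\le2\gamma\int\psi^2\mu'$.

Let $e$ be odd with $\cD(e)=1$. Apply Lemma~\ref{lem:fixed} to the maps $1$ and $\sigma$, for which $c_1(P|_Z)=-\Tr(\sigma\Omega)=2g\mu-4\gamma\mu'$. We get
$$(2g-4\gamma)\int|e|\,\mu'=\int|e|\,(2g\mu-4\gamma\mu')+2g\int|e|\,(\mu'-\mu)\ll\sqrt{\delta_v}+g\sqrt{\eta_v}.$$
Hence
\begin{equation}\label{eq:odd}
\int|e|\,\mu'\ll\sqrt{\kappa_v}.
\end{equation}
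The function $|e|$ descends to $Y$, where it has $\cD\le1/2$. Note also that $\sum_{\text{odd}}\psi_j(x)^2$ is the supremum of $e(x)^2$ over all such $e$.

\emph{The case $\gamma\ge2$.} For $x$ in the support of $\mu'$, \eqref{eq:point} on $Y$ and \eqref{eq:odd} give $e(x)^2\ll\kappa_v+G_Y(\pi x,\pi x)$. The even $\psi_j$ descend to $Y$, so Bessel's inequality gives $\sum_{\text{even}}\int\psi_j^2\mu'\le\eta_v+\tau_v$. Hence, by \eqref{eq:budget} for $Y$,
$$I\ll\gamma\sum_v(\kappa_v+\tau_v)\ll N/g+w_Y,$$
where $w_Y$ is the admissible self-intersection of $Y$. The class $2Q_t$ is the pullback of the class on $Y$ with height $|y-\pi_*\xi|^2$. That class has self-intersection
$$\frac{\gamma\,w_Y}{\gamma-1}+4(\gamma-1)\,|\pi_*\xi-\xi_Y|^2\ge w_Y .$$
So $w_Y\le2Q_t^2\le4\gamma N/g$ by \eqref{eq:N}. Thus $I\ll\varepsilon N$, which contradicts \eqref{eq:lower} for small $\varepsilon$.

\emph{The case $\gamma=1$.} For even $\psi$, the operator $\Omega(\psi)$ commutes with $t$. Its restriction to the image of $t$ is a symmetric operator attached to an elliptic curve, so it is the scalar $\int\psi\,\mu'$. The even functions therefore contribute at most $2\eta\le N/g$ to $I$.

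Let $e$ be odd as above, and suppose that $|e|$ takes the value $h$ on $\Gamma_Y$. If $\Gamma_Y$ is a circle, then $|e|\ge h/2$ on an arc of length $\min(12\tau_v,h^2/4)$. Whether $\Gamma_Y$ is a circle or a point, \eqref{eq:odd} gives
$$h^2\ll\kappa_v+\kappa_v^{1/3}\tau_v^{2/3}.$$
To bound $\tau_v$, pull back an orthonormal basis of functions on $\Gamma_Y$ and apply Bessel's inequality on $\Gamma$. This gives
$$\frac{\tau_v}2\le\int G(x,x)\,\mu'\le\frac{\theta_v}{2g}+2\sqrt{\delta_v\eta_v}.$$
Since $w\le2gN$ and $\eta\le N/2g$, we obtain $\sum_v\tau_v\ll N$. H\"older's inequality now gives $I\ll N/g^{1/3}$. This contradicts \eqref{eq:lower} for large $g$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Suppose that all the pairings in the statement vanish, so that (H) holds. Take $\lambda$ from Proposition~\ref{prop:exists} and $\varepsilon$ from Proposition~\ref{prop:double}. Choose $g_0$ large enough for the three propositions; it is an absolute constant.

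Proposition~\ref{prop:exists} provides a curve $D$ as in Proposition~\ref{prop:involution}. So $X$ has an involution whose quotient has genus at most $\varepsilon g$. By Proposition~\ref{prop:double}, this genus is zero. Thus $X$ is hyperelliptic, contrary to assumption. The assertion about $J(X)$ follows from Lemma~\ref{lem:reduction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (4). Then $\Delta_\xi$ is torsion, by \cite{GS} in the hyperelliptic case and by \cite{So} over $\bar{\mathbb F}_p$. So is the Ceresa cycle \cite[\S1.5]{Zh10}, which gives (3). Torsion of $J(X)$ may be tested over a finite extension \cite[\S2.3]{BLLS}. Hence (3) implies (2), by the comparison recalled in Lemma~\ref{lem:reduction}. Clearly (2) implies (1).

Assume (1), and suppose that $X_{\bar K}$ is not defined over $\bar{\mathbb F}_p$. Some coordinate of its moduli point is then transcendental over $\mathbb F_p$. Complete it to a transcendence basis of $K$, and let $k\subset\bar K$ be the algebraic closure of the field generated by the other basis elements. Then $Kk$ is the function field of a curve over $k$, and $X_{Kk}$ is non-isotrivial. Its Johnson class is the restriction of $J(X)$, so it is torsion. By Theorem~\ref{thm:height}, $X$ is hyperelliptic.
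\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:L}]
Let $K=\mathbb F_q(B)$, and let $j\colon B^\circ\to B$ be the locus of good reduction. Let $\mathcal V$ be the lisse sheaf on $B^\circ$ attached to $H^3_{\mathrm{prim}}(\Jac(X))(2)$. It is pure of weight $-1$. By Theorem~\ref{thm:height}, the class of $\Delta_\xi$ gives a non-zero Frobenius-invariant element of $H^1(B^\circ_{\bar{\mathbb F}_q},\mathcal V)$. By \cite{De}, the weight zero part of this group is $H^1(B_{\bar{\mathbb F}_q},j_*\mathcal V)$, while $H^0$ and $H^2$ of $j_*\mathcal V$ have weights $-1$ and $1$. The trace formula then shows that $L(\mathcal V,s)$ vanishes at $s=0$.
\end{proof}

\begin{thebibliography}{BLLS}
\bibitem[Be]{Be} A.~Beilinson, \emph{Height pairing between algebraic cycles}, Lecture Notes in Math. 1289, Springer, 1987.
\bibitem[BLLS]{BLLS} D.~Bisogno, W.~Li, D.~Litt and P.~Srinivasan, \emph{Group-theoretic Johnson classes and non-hyperelliptic curves with torsion Ceresa class}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023), Art.~8.
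\bibitem[Ce]{Ce} G.~Ceresa, \emph{$C$ is not algebraically equivalent to $C^-$ in its Jacobian}, Ann. of Math. 117 (1983).
\bibitem[CT]{CT} A.~Chambert-Loir and A.~Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier 59 (2009).
\bibitem[Ci]{Ci} Z.~Cinkir, \emph{Zhang's conjecture and the effective Bogomolov conjecture over function fields}, Invent. Math. 183 (2011).
\bibitem[CP]{CP} A.~Collino and G.~P.~Pirola, \emph{The Griffiths infinitesimal invariant for a curve in its Jacobian}, Duke Math. J. 78 (1995).
\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[GZ]{GZ} Z.~Gao and S.-W.~Zhang, \emph{Heights of Ceresa and Gross--Schoen cycles}, arXiv:2407.01304.
\bibitem[GS]{GS} B.~Gross and C.~Schoen, \emph{The modified diagonal cycle on the triple product of a pointed curve}, Ann. Inst. Fourier 45 (1995).
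\bibitem[Gu]{Gu} W.~Gubler, \emph{Non-archimedean canonical measures on abelian varieties}, Compos. Math. 146 (2010).
\bibitem[Ha]{Ha} R.~Hain, \emph{The rank of the normal functions of the Ceresa and Gross--Schoen cycles}, preprint, 2024.
\bibitem[HM]{HM} R.~Hain and M.~Matsumoto, \emph{Galois actions on fundamental groups of curves and the cycle $C-C^-$}, J. Inst. Math. Jussieu 4 (2005).
\bibitem[dJ]{dJ} R.~de Jong, \emph{N\'eron--Tate heights of cycles on jacobians}, J. Algebraic Geom. 27 (2018).
\bibitem[KT]{KT} M.~Kerr and S.~Tayou, \emph{On the torsion locus of the Ceresa normal function}, preprint, 2024.
\bibitem[LS]{LS} J.~Laga and A.~Shnidman, \emph{Vanishing criteria for Ceresa cycles}, Compos. Math. 161 (2025).
\bibitem[LSW]{LSW} N.~Looper, J.~Silverman and R.~Wilms, \emph{A uniform quantitative Manin--Mumford theorem for curves over function fields}, arXiv:2101.11593.
\bibitem[LZ]{LZ} X.~Lu and K.~Zuo, \emph{On the slope conjecture of Barja and Stoppino for fibred surfaces}, Ann. Sc. Norm. Super. Pisa 19 (2019).
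\bibitem[QZ]{QZ} C.~Qiu and W.~Zhang, \emph{Vanishing results in Chow groups for the modified diagonal cycles}, Tunis. J. Math. 6 (2024), and its sequel.
\bibitem[SS]{SS} A.~Shnidman and N.~Sweeting, \emph{Griffiths non-vanishing in families of triple products of curves}, arXiv:2612.00332.
\bibitem[So]{So} C.~Soul\'e, \emph{Groupes de Chow et $K$-th\'eorie de vari\'et\'es sur un corps fini}, Math. Ann. 268 (1984).
\bibitem[Sz]{Sz} L.~Szpiro, \emph{Propri\'et\'es num\'eriques du faisceau dualisant relatif}, Ast\'erisque 86 (1981).
\bibitem[Vo]{Vo} P.~Vojta, \emph{Mordell's conjecture over function fields}, Invent. Math. 98 (1989).
\bibitem[Wi]{Wi} R.~Wilms, \emph{On arithmetic intersection numbers on self-products of curves}, arXiv:1903.12159.
\bibitem[YZ]{YZ} X.~Yuan and S.-W.~Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).
\bibitem[Zh93]{Zh93} S.-W.~Zhang, \emph{Admissible pairing on a curve}, Invent. Math. 112 (1993).
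\bibitem[Zh95]{Zh95} S.-W.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).
\bibitem[Zh10]{Zh10} S.-W.~Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010).
\end{thebibliography}

\end{document}
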